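\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Graphs, Tilings and Generalized Hadamard Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the orders of generalized Hadamard matrices over the additive group of a finite field. For every prime power $q$, we show that there is an integer $t$ such that these matrices exist over $\F_q$ in every order divisible by $(2q)^t$. Hence, for every $k\ge2$, Butson matrices with $k$-th roots of unity as entries exist in all orders divisible by a constant depending only on $k$. For odd $q$ the factor $2$ cannot be omitted. The case $q=2$ solves the bounded exponent problem for real Hadamard matrices.
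\end{abstract}

\maketitle

\section{Introduction}

Generalized Hadamard matrices are a standard source of orthogonal arrays, symmetric nets and optimal codes. Such a matrix is square, has entries in a finite group, and the entrywise quotient of any two distinct rows contains all group elements equally often. For the group of order two these are the real Hadamard matrices. For a group of prime order they are the matrices of Butson \cite{Bu}.

In the real case, Seberry \cite{Se} proved that every $m$ has a multiple $2^tm$ which is the order of a Hadamard matrix, with $t$ about $2\log_2m$. The coefficient of the logarithm was lowered by Craigen \cite{Cr} and others; see \cite{DJ}. The argument for \cite[Lemma~2]{Yo}, which draws on work of Kolpakov and of Mark, gives $t=o(\log m)$. Whether $t$ can be bounded is Problem~13 in the recent survey \cite{EKLO}. The lower bounds in \cite{dLG} for the number of Hadamard orders fall short of positive density.

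Less is known over the additive group of $\F_q$ for odd $q$. The orders $2q$ and $4q$ were obtained in \cite{Bu,Ju,Da}. De~Launey and Dawson \cite{dLD} showed that the order $kq$ occurs if $k$ is the order of a real Hadamard matrix and $q$ is large in terms of $k$. On the other hand, de~Launey \cite{dL} excluded many odd orders. In this paper we fix $q$ and prove that one divisibility condition suffices for existence.

\begin{theorem}\label{main}
For every prime power $q$ there is an integer $t$ such that a generalized Hadamard matrix over $(\F_q,+)$ exists in every order divisible by $(2q)^t$.
\end{theorem}

We obtain the matrix by cutting a complete directed graph into boundedly many regular graphs, each of which supports an orthogonal matrix after a bounded blow-up. The number of vertices need not have any useful divisor. We therefore split the vertices into parts carrying different abelian groups, any two of which have a large direct factor in common.

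Section~2 fixes notation and collects the number theory that we need. Section~3 introduces orthogonal matrices over group rings and shows how to add them without using a minus sign. In Section~4 we prove that their orders can be chosen almost freely. The graph is decomposed in Section~5, and Section~6 completes the proof. Consequences are discussed in Section~7.

\section{Preliminaries and Notation}

Throughout, $q$ is fixed, and implied constants depend only on $q$ unless stated otherwise. We write $[0,k)=\{0,\dots,k-1\}$, and $J$ denotes a matrix of ones. Let $G$ be the additive group of $\F_q$, written multiplicatively, with $[x]$ corresponding to $x\in\F_q$. We compute in the commutative, torsion-free ring
$$R=\Z[G]\Big/\Bigl(\sum_{g\in G}g\Bigr).$$
This ring and all group rings over it carry the involution that inverts group elements. For matrices, $*$ includes transposition.

\begin{defn}
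A {\bf weighing matrix} of weight $w>0$ is a square matrix $W$ with entries in $G\cup\{0\}$ such that $WW^*=wI$ over $R$, and hence also $W^*W=wI$. The {\bf support} of a matrix is the zero-one matrix marking its nonzero entries. A weighing matrix without zeros is called {\bf Hadamard}, and its order is a {\bf Hadamard order}.
\end{defn}

These Hadamard matrices are exactly the generalized Hadamard matrices over $G$. Kronecker products show that a product of Hadamard orders is a Hadamard order. The next device is familiar in the real case; compare \cite{Mi,Cr}.

\begin{lemma}\label{flat}
Let $W=(W_{ij})$ be a weighing matrix with $\mu\times\mu$ square blocks of equal size, whose supports add up to a zero-one matrix $S$. If $H$ is Hadamard of order $\mu$, then $(H\otimes I)W(H\otimes I)$ is a weighing matrix with support $J_\mu\otimes S$.
\end{lemma}

\begin{proof}
Orthogonality is preserved. Each block of the product has the form $\sum_{i,j}g_{ij}W_{ij}$ with $g_{ij}\in G$, and the summands have disjoint supports.
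\end{proof}

We shall build our groups from cyclic groups with orders in
$$\cV=\{(\ell+1)/2:\ \ell\text{ prime},\ \ell\equiv1\bmod 4q\}.$$
Every element of $\cV$ is prime to $2q$.

\begin{facts}\label{facts}
\begin{itemize}
\item[a)] For each $\epsilon>0$, every sufficiently large integer $N$ is a sum of three positive integers with no prime factor exceeding $N^\epsilon$ \cite{BS}.
\item[b)] There is an integer $e\ge10$ such that, with $\delta=10/e$, the set $\cV(X)$ of those $v\in\cV\cap(X,2X]$ having no prime factor below $X^\delta$ has $\gg X/\log^2X$ elements for large $X$. This is the standard lower bound sieve for shifted primes, obtained from the fundamental lemma and the Bombieri--Vinogradov theorem \cite{HR,IK}.
\item[c)] If $r(N)$ counts the representations of $N$ as a sum of two primes, then $\sum_{N\le x}r(N)^2\ll x^3/\log^4x$. A set containing $0$ with Schnirelmann density at least $\alpha>0$ is an additive basis of order bounded in terms of $\alpha$ \cite[Chapter~7]{Na}.
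\item[d)] If $\mathcal S$ is a set of integers in $(X,2X]$ and the points $\alpha_i$ are $\Delta$-separated modulo $1$, then the large sieve inequality \cite[Chapter~7]{IK} gives
$$\sum_i\Bigl|\sum_{s\in\mathcal S}\exp(2\pi\sqrt{-1}\,\alpha_is)\Bigr|^2\le(X+1+\Delta^{-1})|\mathcal S|.$$
\item[e)] An additive semigroup generated by positive integers not exceeding $Y$ contains every multiple of their greatest common divisor that is at least $Y^2$ (Schur's bound).
\end{itemize}
\end{facts}

An element of $\cV(X)$ has $O(1)$ prime factors, so it shares a factor with only $O(X^{1-\delta})$ others. Thus, for large $X$, the set $\cV(X)$ contains at least $X^{\delta/2}$ pairwise coprime numbers.

\begin{lemma}\label{basis}
There is a $t_0$ such that, for every prime $p$, each positive integer is a sum of at most $t_0$ elements of $\{1\}\cup\{v\in\cV:p\nmid v\}$.
\end{lemma}

\begin{proof}
Among the primes $\ell\le x$ with $\ell\equiv1\bmod4q$, we estimate the proportion for which $p$ divides $(\ell+1)/2$. It is zero if $p\mid2q$. Otherwise it is at most $\frac12+o(1)$, uniformly in $p$. This follows from the prime number theorem for progressions if $p\le7$, from the Brun--Titchmarsh inequality if $11\le p\le\sqrt x$, and trivially if $p>\sqrt x$.

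So $\gg x/\log x$ primes remain. By Facts~\ref{facts}c) and the Cauchy--Schwarz inequality, they have $\gg x$ distinct pairwise sums once $x$ exceeds a bound independent of $p$. Since $1$ is an allowed summand, the sums of at most two allowed summands have Schnirelmann density bounded below independently of $p$. Now apply the second part of Facts~\ref{facts}c).
\end{proof}

\begin{lemma}\label{moduli}
Fix $k$ and let $B$ be sufficiently large. There are $v_1,\dots,v_k\in\cV(B)$ such that for any integers $b_1,\dots,b_k$ one can find $v_i',v_i''\in\cV(B^e)$ with
$$v_i'+v_i''\equiv b_i\pmod{v_i^4}$$
and with all $3k$ numbers $v_i,v_i',v_i''$ pairwise coprime.
\end{lemma}

\begin{proof}
Put $X=B^e$ and $\mathcal S=\cV(X)$, and let $f(\alpha)$ be the exponential sum over $\mathcal S$. Take at least $B^{\delta/2}$ pairwise coprime $v\in\cV(B)$. The fractions $j/v^4$ with $0<j<v^4$ are distinct and $(2B)^{-8}$-separated. By the large sieve, all but $O(X/|\mathcal S|)=O(\log^2B)$ of these $v$ satisfy
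$$\sum_{0<j<v^4}|f(j/v^4)|^2\le|\mathcal S|^2/2.$$
Choose $v_1,\dots,v_k$ with this property. By Fourier inversion, each class modulo $v_i^4$ contains the sum of at least $|\mathcal S|^2/(2v_i^4)\gg X^2/(B^4\log^4B)$ pairs from $\mathcal S$.

We pick the pairs in turn. All prime factors of elements of $\mathcal S$ are at least $X^\delta=B^{10}$, so none divides a $v_i$. Only $O_k(X^2/B^{10})$ pairs have a common factor, or share a factor with an earlier pair. Hence a suitable pair always remains.
\end{proof}

\section{Arrays and Their Sums}

In the real case, two commuting orthogonal matrices $U,V$ are combined in $\left(\begin{smallmatrix}U&V\\-V^*&U^*\end{smallmatrix}\right)$. For $q>2$ no element of $G$ equals $-1$ in $R$. We recover the sign from the difference between elliptic and hyperbolic quadratic forms.

\begin{lemma}\label{seed}
There are Hadamard matrices $H_{11},H_{12},H_{21},H_{22}$ of order $h=4q^6$ such that the block matrix $(H_{ij})$ is Hadamard.
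\end{lemma}

\begin{proof}
Let $Q$ be a quadratic form on $\F_q^2$ with nondegenerate polar form $b$. The matrix $F_Q=([b(x,y)])$ is Hadamard. So are
$$A_Q=([Q(x+y)]),\qquad C_Q=([b(x,y)-Q(x)]),$$
which arise from it by scaling rows and columns. Since
$$Q(x+y)-b(x',y)+Q(x')=Q(x+y-x')+b(x,x'),$$
we have $A_QC_Q^*=s_QF_Q$ with $s_Q=\sum_u[Q(u)]$.

The norm form $Q$ of $\F_{q^2}$ takes the value $0$ once and every other value $q+1$ times, so $s_Q=-q$. For $Q'(u)=u_1u_2$ the counts are $2q-1$ and $q-1$, so $s_{Q'}=q$. There is a permutation matrix $P$ with $F_Q=PF_{Q'}$. Therefore
$\left(\begin{smallmatrix}A_Q&PA_{Q'}\\C_Q&C_{Q'}\end{smallmatrix}\right)$
is Hadamard of order $2q^2$. In particular, there is a Hadamard matrix of order $4q^4$, and we tensor all four blocks with it.
\end{proof}

We call the powers of $h$ {\bf round}. Round numbers are Hadamard orders, and so is $2h$.

\begin{lemma}\label{sum}
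Let $U,V$ be $K\times K$ matrices over an $R$-algebra with involution, such that the entries of $U$ commute with those of $V$ and $V^*$. Suppose that $UU^*=U^*U=\alpha I$ and $VV^*=V^*V=\beta I$ with $\alpha,\beta$ central. Let $\xi,\eta$ be central unitary elements. Then there is a matrix $W$ of order $2hK^2$ with
$$WW^*=W^*W=h(\alpha+\beta)I$$
whose entries, apart from zeros and up to factors from $G$, are
$$\eta^ju\quad\text{and}\quad\xi\eta^ju^*,$$
once for each $j\in[0,h^2K)$ and each of the $2K^2$ entries $u$ of $U$ and $V$.
\end{lemma}

\begin{proof}
The matrix $U'=U\otimes I_K$ commutes with $V'=I_K\otimes V$ and its adjoint. Lemma~\ref{seed} gives $H_{11}H_{21}^*+H_{12}H_{22}^*=0$ and $H_{11}^*H_{12}+H_{21}^*H_{22}=0$. Hence
$$\begin{pmatrix}H_{11}\otimes U'&H_{12}\otimes V'\\ \xi H_{21}\otimes V'^*&\xi H_{22}\otimes U'^*\end{pmatrix}$$
satisfies both identities. Within each block, rows and columns are indexed by $(i,a,b)\in[0,h)\times[0,K)^2$. Multiply row $(i,a,b)$ by $\eta^{i+h^2d}$, where $d\in[0,K)$ is congruent to $a-b$ modulo $K$. Multiply column $(i,a,b)$ by $\eta^{hi}$. The $h^2K$ occurrences of any one entry $u$ or $u^*$ then receive each exponent in $[0,h^2K)$ once.
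\end{proof}

\begin{defn}
Let $T$ be a finite subset of an abelian group $\Gamma$, and let $y$ generate an infinite cyclic group. An {\bf array} on $T$ of {\bf order} $K$ and {\bf index} $c$ is a $K\times K$ matrix $U$ over $R[\Gamma\times\langle y\rangle]$ with two properties.
\begin{itemize}
\item[i)] Each monomial $\gamma y^j$ with $\gamma\in T$ and $j\in[0,cK)$ occurs in exactly one entry, with a coefficient from $G$, and no other monomial occurs.
\item[ii)] $UU^*=U^*U=c\,\omega I$ for some $\omega\in R[\Gamma]$, called the {\bf norm}.
\end{itemize}
We let $\cK_c(T)$ be the set of orders of arrays on $T$ with index $c$ and norm $|T|$. For the interval $T=\{1,z,\dots,z^{D-1}\}$ in an infinite cyclic group we write $\cK_c(D)$.
\end{defn}

An array may be translated by an element of $\Gamma$, or mapped by a homomorphism that is injective on $T$. We call $T$ {\bf symmetric} if $T=\gamma T^{-1}$ for some $\gamma\in\Gamma$. The last two rules below are analogues of the concatenation and multiplication of complementary sequences in \cite{Cr} and \cite{Tu2}.

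\begin{lemma}\label{rules}
\begin{itemize}
\item[i)] For fixed $T$, index and norm, the orders of arrays are closed under addition.
\item[ii)] Arrays on $T_1$ and $T_2$ with $|T_1T_2|=|T_1||T_2|$ give an array on $T_1T_2$, and orders, indices and norms multiply. In particular, the order and index of an array can both be multiplied by any Hadamard order, keeping the norm.
\item[iii)] Let $T_1,\dots,T_t$ be disjoint, with $T_1\cup\dots\cup T_i$ symmetric for $2\le i\le t$. Arrays on the $T_i$ of common order $K$ and index $c$ give an array on their union of order $(h^2K)^{2^{t-1}}$ and index $ch^{t-1}$. Its norm is the sum of their norms.
\item[iv)] If $K\in\cK_c(D_1)\cap\cK_c(D_2)$ is a Hadamard order, then $K\in\cK_c(cKD_1D_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
For i) take $U_1\oplus y^{cK_1}U_2$. For ii) take $U_1(y)\otimes U_2(y^{c_1K_1})$. Note also that a Hadamard matrix $H$ of order $k$ gives the array $(H_{ij}y^{i+kj})_{i,j\in[0,k)}$ on $\{1\}$, of order $k$, index $k$ and norm $1$.

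For iii), first let $t=2$, and write the union as $T=\gamma T^{-1}$. Put $L=ch^2K^2$ and apply Lemma~\ref{sum} with $\eta=y^{cK}$ and $\xi=\gamma y^{L+cK-1}$. The entries $\eta^ju$ supply the elements of $T$ with all $y$-exponents in $[0,L)$. The entries $\xi\eta^ju^*$ supply them with all exponents in $[L,2L)$. We obtain order $2hK^2$ and index $ch$, and by i) also order $h^2K^2$.

Inductively, the first $i$ sets carry an array of index $ch^{i-1}$ and order $h^{-2}(h^2K)^{2^{i-1}}$. This order is a multiple of $h^{i-1}K$, so by i) and ii) the array on $T_{i+1}$ can be given the same order and index. A last use of i) gives the stated order.

For iv) take $U_1(z,y)\,H\,U_2(z^{D_1},z^{D_1D_2})$, with $H$ Hadamard of order $K$. Each pair of monomials from the two outer factors contributes to exactly one entry. Their products are the $z^iy^j$ with $i\in[0,cKD_1D_2)$ and $j\in[0,cK)$, each occurring once.
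\end{proof}

Our basic examples come from trace sequences like those in \cite{Tu1}.

\begin{proposition}\label{paley}
There are round numbers $c,K$ such that $K\in\cK_c(\Z_v)$ for all $v\in\cV$. Moreover, there is a round number $c_1$ such that, for all $v\in\cV\cup\{1\}$, the number $c_1v$ is a Hadamard order and lies in $\cK_{c_1}(v)$.
\end{proposition}

\begin{proof}
Let $\ell=2v-1$. Then $\F_{\ell^2}^\times=X\times Y$, where $X$ and $Y$ have the coprime orders $v$ and $2(\ell-1)$. The group $P$ of $q$-th powers in $\F_\ell^\times$ has index $2q$ in $Y$. Choose a map $\varphi:\F_\ell^\times\to G$ inducing a bijection on $\F_\ell^\times/P$. For $u$ in a transversal of $Y/P$ and $g\in G$, let $f_{u,g}\in R[X]$ have coefficient $\varphi(\Tr(ux))$ at $x$ if $\Tr(ux)\ne0$, and coefficient $g$ otherwise.

Consider the coefficient of $s\ne1$ in $\sum f_{u,g}f_{u,g}^*$. Since $s\notin\F_\ell$, the map $\zeta\mapsto(\Tr(s\zeta),\Tr\zeta)$ is a bijection from $\F_{\ell^2}$ to $\F_\ell^2$. The products $ux$ form a transversal of $\F_{\ell^2}^\times/P$. Thus the terms with two nonzero traces add up to
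$$\frac q{|P|}\sum_{a,b\in\F_\ell^\times}\varphi(a)\varphi(b)^{-1}=0.$$
In each remaining term exactly one trace vanishes, and summing over $g$ gives zero. Hence $\sum f_{u,g}f_{u,g}^*=2q^2v$.

Repeat these $2q^2$ elements equally often to form a list $f_0,\dots,f_{h-1}$. Then $f_iz^i$ is an array on $Xz^i$ of order and index $1$, with norm $f_if_i^*$. Lemma~\ref{rules}iii) joins them into an array of norm $hv$, with round order $K$ and round index $c'$ independent of $v$. Substituting $z=y^{c'K}$ gives $K\in\cK_c(X)$ with $c=c'h$.

Now replace $y$ by the cyclic shift of order $cK$, and the elements of $X$ by their regular permutation matrices. Lemma~\ref{flat} gives a Hadamard matrix of order $c_1v$, where $c_1=cK^2$. Such a matrix also exists for $v=1$. Index its rows by $(i,i')\in[0,v)\times[0,c_1)$ and its columns by $j\in[0,c_1v)$. Multiplying its entries by $z^iy^{i'+c_1j}$ proves the last assertion.
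\end{proof}

\section{Arrays of Flexible Order}

We need arrays whose order can be prescribed and is only a small power of $|T|$. We first allow a large power.

\begin{lemma}\label{poly}
There are round numbers $c_2,c_3$ and a number $\theta>0$ such that, for all $D\ge1$, every multiple $K$ of $c_3$ with $K\ge c_3D^\theta$ lies in $\cK_{c_2}(D)$.
\end{lemma}

\begin{proof}
Given a prime $p$, write $D=\sum v_i$ as in Lemma~\ref{basis}. The number $c_1\prod v_i$ lies in every $\cK_{c_1}(v_i)$. Place the intervals side by side and apply Lemma~\ref{rules}iii) and ii). With $c_2=c_1h^{t_0}$, we find that $\cK_{c_2}(D)$ contains a number $h^jm_p$, where $j=O(1)$ and $m_p\le D^{O(1)}$ is prime to $ph$. As $p$ varies, the greatest common divisor of these numbers divides a fixed round number. Facts~\ref{facts}e) finishes the proof.
\end{proof}

\begin{proposition}\label{small}
There is a round number $c_4$ with the following property. For each $\epsilon>0$ there is a round number $c(\epsilon)$ such that, for all $D\ge1$, every multiple $K$ of $c(\epsilon)$ with $K\ge c(\epsilon)D^\epsilon$ lies in $\cK_{c_4}(D)$.
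\end{proposition}

\begin{proof}
Fix an integer $s\ge3\theta+1$ and put $c_4=c_2h^{3s}$. Choose an integer $f\ge2^{3s+1}/\epsilon$. In this proof constants may depend on $f$. Lemmas~\ref{poly} and~\ref{rules}ii) cover any finite set of values of $D$, so let $D$ be large, and put $B=D^{1/(sf+1)}$.

Take pairwise coprime $v_1,\dots,v_s\in\cV(B)$ with product $P$, and set
$$K_j=c_3c_1^sP/v_j.$$
This is a Hadamard order by Proposition~\ref{paley}. Since $K_j\ge c_3B^{3\theta}$, it lies in $\cK_{c_2}(d)$ for every $d\le B^3$.

Let $x\le B^{2f}$ be a positive integer with no prime factor above $B$. Group its prime factors greedily into products in $(B^2,B^3]$. There are fewer than $f$ such products, so $x$ is a product of $f$ positive integers not exceeding $B^3$. Starting from $K_j\in\cK_{c_2}(1)$ and using Lemma~\ref{rules}iv) $f$ times, we obtain
\begin{equation}\label{smooth}
K_j\in\cK_{c_2}\bigl((c_2K_j)^fx\bigr).
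\end{equation}

Write $D=(c_2c_3c_1^s)^fD'+D''$ by division with remainder. Then $D''$ is bounded, and $D'>sP^f$ for large $D$. By the Chinese remainder theorem there are positive integers $x_j$ with
$$D'=\sum_{j=1}^sx_j(P/v_j)^f,\qquad\text{so that}\qquad D=\sum_{j=1}^s(c_2K_j)^fx_j+D''.$$
Here $x_j\le D/B^{(s-1)f}\le B^{2f}$. By Facts~\ref{facts}a), each $x_j$ is a sum of at most three positive integers with no prime factor above $B$.

Apply \eqref{smooth} to these summands, and Lemma~\ref{poly} to $D''$ if it is nonzero. Then $D$ is a sum of at most $3s+1$ numbers $d$ with $c'P\in\cK_{c_2}(d)$, for one bounded round number $c'$. By Lemma~\ref{rules}iii) and ii), the set $\cK_{c_4}(D)$ contains a number $h^jP^i$ with $j$ bounded and $i\le2^{3s}$.

Repeat the argument with $s$ further elements of $\cV(B)$ that are prime to $P$. The two resulting orders have a bounded round number as greatest common divisor, and both are $O(D^{\epsilon/2})$. The claim follows from Facts~\ref{facts}e).
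\end{proof}

\begin{defn}
A {\bf box} of rank $k$ in an abelian group $\Gamma$ is a set of products $\gamma_0\gamma_1^{i_1}\cdots\gamma_k^{i_k}$ with $i_j\in[0,D_j)$, all of which are distinct. For $T\subset\Gamma$ we put
$$\widehat T=T\cup\sigma T^{-1}\subset\Gamma\times\langle\sigma\rangle,$$
where $\sigma$ has order two. This set is always symmetric.
\end{defn}

\begin{theorem}\label{boxes}
Given $t$ and $\epsilon>0$, there are round numbers $c,c'$ with the following property. If $T$ is a nonempty disjoint union of at most $t$ boxes of rank at most $t$, then $\cK_c(\widehat T)$ contains every multiple $K$ of $c'$ with $K\ge c'|T|^\epsilon$.
\end{theorem}

\begin{proof}
We may take all boxes $T_i$ to have rank $t$, by adding sides of length one. Let $\epsilon'=\epsilon/(t2^{t+1})$ and $u=\lceil|T|^{\epsilon'}\rceil$. By Proposition~\ref{small} and Lemma~\ref{rules}ii),
$$(c(\epsilon')u)^t\in\cK_{c_4^t}(T_i)\cap\cK_{c_4^t}(\sigma T_i^{-1}).$$
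Use Lemma~\ref{rules}iii), first for each $\widehat T_i$ and then for their union, and raise the index to a fixed round number $c$. Then $\cK_c(\widehat T)$ contains a number $h^ju^i$, with $i\le t2^t$ and $j$ bounded in terms of $t$ and $\epsilon$. The same holds with $u+1$ in place of $u$, and Facts~\ref{facts}e) applies.
\end{proof}

\section{Tilings of the Complete Graph}

We regard $J_n$ as the adjacency matrix of the complete directed graph with loops. Put
$$a=4e+3,\qquad r=18a,\qquad\rho=6a(7+2e),$$
and fix round numbers $\kappa\ge r(r+5)$ and $\nu\ge(2a+1)r\kappa$. For a large integer $m$, let
$$w=\nu m,\qquad n=\kappa w,\qquad B=w^{1/(\rho+1)}.$$
Asymptotic statements refer to $m\to\infty$. We shall cut $J_n$ into $w$-regular graphs.

\subsection{The groups.}
Choose $6a$ {\it main moduli} in $\cV(B)$ by Lemma~\ref{moduli}. Divide them into six sets of size $a$, called {\it types}. Arrange the types in three pairs of {\it partners} $\tau,\tau'$, and let $P_\tau$ be the product of the elements of $\tau$. By the same lemma, we attach to each $v\in\tau$ two {\it auxiliary moduli} $v',v''\in\cV(B^e)$ with
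\begin{equation}\label{cong}
P_{\tau'}^3(P_\tau/v)^4(v'+v'')\equiv w\pmod{v^4},
\end{equation}
in such a way that all $r$ moduli are pairwise coprime.

Let $\Gamma_v=\Z_v^3\times\Z_v^4$ for a main modulus and $\Gamma_v=\Z_v$ for an auxiliary one. Then
$$|\Gamma_v|\ll B^e,\qquad\Pi:=\prod_v|\Gamma_v|\asymp B^\rho\asymp n/B.$$
Inside $\prod_v\Gamma_v$, let $L_\tau$ be the product of the factors $\Z_v^3$ with $v\in\tau$. Thus $|L_\tau|=P_\tau^3$. Let $\mathcal F_\tau$ consist of the $2a$ subgroups
$$L_{\tau'}\times\prod_{u\in\tau\setminus\{v\}}\Z_u^4\times\Z_{\tilde v},\qquad v\in\tau,\quad\tilde v\in\{v',v''\}.$$
They contain $L_{\tau'}$ and involve none of the factors of $L_\tau$. By \eqref{cong},
\begin{equation}\label{M}
M_\tau:=\sum_{F\in\mathcal F_\tau}|F|\equiv w\pmod{P_\tau^4}.
\end{equation}

For each modulus $v$, let $A_v=\prod_{u\ne v}\Gamma_u$. A type $\tau$ is {\it admissible} for $v$ if $v$ neither lies in $\tau\cup\tau'$ nor is attached to an element of $\tau\cup\tau'$. In that case $A_v$ contains $L_\tau$ and all members of $\mathcal F_\tau$. Each modulus has two admissible pairs of partners, so any two moduli have a common admissible type.

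\subsection{The parts.}
For each modulus choose $x_v$ with $x_v|A_v|\equiv n/\nu$ modulo $|\Gamma_v|$, and with $x_v|A_v|$ within $\Pi$ of $n/(r\nu)$. Then $\sum_vx_v|A_v|$ differs from $n/\nu$ by a bounded multiple of $\Pi$, which we remove by changing one $x_v$. The {\it parts}
$$V_v=\Z_\nu\times\Z_{x_v}\times A_v$$
now have sizes $(1+o(1))n/r$ adding up to $n$. Their disjoint union is our vertex set. For $T\subset V_v$, let $\Cay(T)$ be the sum of the permutation matrices of the translations of $V_v$ by elements of $T$. A {\it slab} is a coset of $A_v$ in $V_v$.

For two parts $V_v,V_u$, put $C_0=A_v\cap A_u$ and $C=\Z_\nu\times C_0$. Then
$$V_v=(\Z_{x_v}\times\Gamma_u)\times C,\qquad V_u=(\Z_{x_u}\times\Gamma_v)\times C.$$
Hence $V_v\sqcup V_u=X\times C$, where $X$ is the disjoint union of the two first factors. Every permutation of $X$ commutes with the translations by $C$.

A subset of a product of $O(1)$ cyclic groups is called {\it simple} if it is a disjoint union of $O(1)$ products of intervals. Boundedly many unions, intersections and complements preserve simplicity. Listing the products one after another, each lexicographically, orders a simple set so that every set of consecutive elements is simple. We always use such an order. If $L$ is a product of some of the cyclic factors, then an $L$-invariant simple set is the product of $L$ with a simple set in the other factors.

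\subsection{The layers.}

\begin{proposition}\label{tiling}
For large $m$, the matrix $J_n$ is a sum of zero-one matrices, called {\bf layers}, with the following properties.
\begin{itemize}
\item[i)] Each layer lives on one part or on the union of two parts, and has all row and column sums $w$ there. It has a type $\tau$ admissible for these parts. Every part belongs to exactly $\kappa$ layers.
\item[ii)] A layer is the sum, over its parts $V_v$, of the matrices
$$\Cay(T_v)+\sum_{F\in\mathcal F_\tau}\Cay(\{j_F\}\times\{0\}\times F),$$
together with, if it has two parts, at most $n/|C|$ matrices $\pi\otimes J_C$, where $\pi$ permutes $X$.
\item[iii)] The set $T_v$ is simple, is $L_\tau$-invariant, and contains a slab $\{j\}\times\{0\}\times A_v$. The elements $j,j_F\in\Z_\nu$ are the same for both parts of a layer.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: edges between parts.} Consider two parts with $|V_v|=\alpha|C|$ and $|V_u|=\beta|C|$, where $\alpha\le\beta$. Since $\beta-\alpha=o(\beta)$, there is a simple set $\Delta\subset I\times\Gamma_v$ of size $\beta-\alpha$, where $I\subset\Z_{x_u}\setminus\{0\}$ is an interval of length $o(x_u)$. For different pairs we use disjoint intervals.

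Form a directed graph on $X$ from all edges between its two pieces, in both directions, together with the Cayley graph of $\Delta$ on the second piece. It is $\beta$-regular, so by K\"onig's theorem it is a sum of $\beta$ permutation matrices $\pi$. The matrices $\pi\otimes J_C$ cover exactly the edges between $V_v$ and $V_u$ and those of $\Cay(\Delta\times C)$.

Distribute these matrices as evenly as possible among $k=\lfloor\kappa/r\rfloor+1$ layers of a common admissible type. Each such layer $\lambda$ receives the degree
$$d_\lambda=\Bigl(\frac\kappa{rk}+o(1)\Bigr)w,\qquad\frac\kappa{rk}<1.$$
After doing this for all pairs, each part lies in $(r-1)k\le\kappa-6$ layers. Bring this number up to $\kappa$ with {\it inner} layers, living on that part alone, and use every admissible type at least once. For these put $d_\lambda=0$.

\smallskip
{\it Step 2: prescribed edges within a part.} There are at most $r\kappa$ layers, so we can give each of them its own $2a+1$ distinct elements $j,j_F$ of $\Z_\nu$. Fix a part $V_v$. It remains to distribute the elements of $V_v$ outside the sets $\Delta\times C$ lying in it, giving $w-d_\lambda$ elements to each layer $\lambda$ through $V_v$. The totals agree, since
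$$\sum_\lambda d_\lambda=n-|V_v|+\sum|\Delta\times C|.$$

Each layer, of type $\tau$ say, receives its slab $\{j\}\times\{0\}\times A_v$ and its cosets $\{j_F\}\times\{0\}\times F$. The complement of such a coset in its slab is $L_{\tau'}$-invariant, and we give it to an inner layer of type $\tau'$. The complement of $\Delta\times C$ in $\Z_\nu\times I\times A_v$ is $C_0$-invariant, and we give it to one of the layers of the corresponding pair.

So far $o(n)$ elements have been assigned, and the others form a simple union of slabs. Each layer still needs $s_\lambda\gg w$ elements. Let $k_\lambda=|L_\tau|$, where $\tau$ is its type. By \eqref{M} and the invariance just noted, $k_\lambda$ divides $s_\lambda$.

\smallskip
{\it Step 3: the remaining slabs.} Label as $1$ and $2$ two inner layers of different types, so that $k_1$ and $k_2$ are coprime. Suppose that $s$ is a multiple of $\operatorname{lcm}(k_\lambda,k_i)$, where $i\in\{1,2\}$. We can give exactly $s$ elements to $\lambda$ as follows. Take $\lfloor s/|A_v|\rfloor$ consecutive free slabs. In one further slab take the required number of consecutive cosets of the group generated by the two groups $L_\tau$ concerned, and give the rest of that slab to layer $i$. Both layers receive simple, invariant sets.

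For $\lambda\ne1,2$, the numbers $\operatorname{lcm}(k_\lambda,k_1)$ and $\operatorname{lcm}(k_\lambda,k_2)$ have greatest common divisor $k_\lambda$, and both divide $|A_v|=o(n)$. Hence $s_\lambda$ is the sum of a nonnegative multiple of each, and two such moves complete $\lambda$. All these moves together give only $o(n)$ elements to layers $1$ and $2$. These two therefore still need $\gg w$ elements each, and the free slabs never run out.

Their final needs $s_1,s_2$ satisfy $k_1\mid s_1$ and $k_2\mid s_2$. Also $s_1+s_2$ is a multiple of $|A_v|$, and so of $k_1k_2$. Thus $k_1k_2$ divides $s_1$. One more move completes layer $1$, and layer $2$ takes what is left. We made $O(1)$ assignments in all, so the sets $T_v$ are simple.
\end{proof}

\section{Weighing Matrices on the Layers}

Let $\sigma$ act as the interchange of two points. For a zero-one matrix $S$ on a set $\Omega$, define
$$\widehat S=S\otimes I_2+S^T\otimes\sigma$$
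on $\Omega\times\Z_2$. If $S$ is the sum of the permutation matrices representing a set $T$, then $\widehat S$ is the corresponding sum for $\widehat T$. Note that $\sigma\widehat S^{\,T}=\widehat S$.

\begin{proposition}\label{sign}
There is a round number $K$, depending only on $q$, with the following property. Put $\mu=2hK^2$ and $N=2h^2K^3$. If $m$ is large and $S$ is a layer with vertex set $\Omega$, then there is a weighing matrix of weight $2hKw$ with $\mu\times\mu$ blocks, whose supports add up to $\widehat S\otimes J_N$.
\end{proposition}

\begin{proof}
Write $P,L,M$ for $P_\tau,L_\tau,M_\tau$. For an inner layer put $C_0=A_v$ and $C=\Z_\nu\times C_0$. A bar denotes removal of the direct factor $L$, so that $\Omega=L\times\overline\Omega$ and $C=L\times\overline C$.

Let $E\subset\overline C$ be the union of the cosets $\{j_F\}\times F$. Then $S=S_0+S_1$, where $S_1$ is the sum of the translations of $\Omega$ by elements of $E$, and $S_0=J_L\otimes\overline S_0$. By \eqref{M}, the matrix $\overline S_0$ is regular of degree $PD$, where
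$$D=(w-M)/P^4$$
is a positive integer. We treat $S_0$ and $S_1$ separately and then add the results.

\smallskip
{\it Step 1: cutting $\overline S_0$ into $P$ pieces of degree $D$.} For an inner layer, cut $\overline T_v$ into sets of $D$ consecutive elements.

Now let the layer have two parts $V_v,V_u$. Its permutations $\pi$ need not commute, so each piece will contain at most one of them. Both $\overline T_v$ and $\overline T_u$ contain the subset $\{j\}\times\overline C_0$ of $\overline C$. Since $n/|C_0|\ll B^{2e+1}$ and $P\ge B^{4e+3}$, the number of permutations times $D$ is at most
$$\frac n{|C_0|}\cdot\frac n{P^4}=\Bigl(\frac n{|C_0|}\Bigr)^2\frac{|\overline C_0|}P\le|\overline C_0|$$
for large $m$. We can therefore take successive sets $\Phi_\pi$ of fewer than $D$ consecutive elements of $\{j\}\times\overline C_0$, such that $D$ divides $|\overline C|+|\Phi_\pi|$.

Let the abelian group $\langle z\rangle\times\overline C$ act on $\overline\Omega$, with $z$ acting as $\pi$. Cut $z\overline C\cup\Phi_\pi$ into sets of $D$ consecutive elements. After all the $\Phi_\pi$ have been removed, the remainders of $\overline T_v$ and $\overline T_u$ are simple. They have the same size, which is a multiple of $D$. Cut them likewise, and pair each set from $V_v$ with one from $V_u$.

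In either case we have $P$ pieces. Each is given by a disjoint union of $O(1)$ boxes of rank $O(1)$ in an abelian group, or is the direct sum of two such pieces on the two parts.

\smallskip
{\it Step 2: a matrix for $S_0$.} Apply Theorem~\ref{boxes} with these bounds and $\epsilon=1/(\rho+1)$. The constants $c,c'$ depend only on $q$. By Proposition~\ref{paley} we may enlarge $c'$, independently of $m$, so that $c'P^2$ is a Hadamard order. As $D^\epsilon\le B\le P$, we have $c'P\in\cK_c(\widehat T)$ for each set $T$ from Step~1.

In these arrays, replace group elements by their permutation matrices and $y$ by the cyclic shift of order $cc'P$. For a paired piece, take the entrywise direct sum of its two arrays. The direct sum over all $P$ pieces is then a weighing matrix of weight $2cD$ with $c'P^2\times c'P^2$ blocks. Their supports add up to $\widehat{\overline S_0}\otimes J_{cc'P}$.

Lemma~\ref{flat} gives, after reordering, a weighing matrix with support $J_{KP^3}\otimes\widehat{\overline S_0}$, where $K=c(c')^2$. Since $|L|=P^3$, we can read this as a $K\times K$ block matrix $(Y_{ij})$ in which every block has support $\widehat S_0$. Its weight is $2K(w-M)$. Every matrix used commutes with the translations by $\overline C\times\langle\sigma\rangle$, and hence so does every $Y_{ij}$.

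\smallskip
{\it Step 3: a matrix for $S_1$.} Each $F\in\mathcal F_\tau$ is a product of $7a-3$ cyclic groups with orders in $\cV$. Apply Proposition~\ref{paley} and Lemma~\ref{rules}ii) to the $4a$ cosets that make up $\widehat E$. Then use Lemma~\ref{rules}iii), first for each $\widehat{\{j_F\}\times F}$ and then for their union. This gives an array on $\widehat E$ of norm $2M$, whose order and index are round and independent of $m$.

Replace $y$ by a cyclic shift and use Lemma~\ref{flat} as before. We obtain a weighing matrix $(Z_{ij})$ with a fixed round number of block rows. Each block has support $\widehat S_1$ and is an $R$-linear combination of translations by $\overline C\times\langle\sigma\rangle$. Tensoring with Hadamard matrices and enlarging $K$, we may assume that both $(Y_{ij})$ and $(Z_{ij})$ have $K$ block rows. Their weights are then $2K(w-M)$ and $2KM$.

\smallskip
{\it Step 4: addition.} Let $y$ be the cyclic shift on a new tensor factor of size $N$. The blocks $Y_{ij}$ commute with all blocks of $Z$ and $Z^*$. We may thus apply Lemma~\ref{sum} to
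$$U=(Y_{ij}y^{i+Kj}),\quad V=(Z_{ij}y^{i+Kj}),\quad\eta=y^{K^2},\quad\xi=\sigma y^{N/2+K^2-1},$$
where $i,j\in[0,K)$. The result has $\mu\times\mu$ blocks and weight $2hKw$. The supports of the blocks $\eta^ju$ add up to $\widehat S\otimes\sum_{0\le l<N/2}y^l$. Those of the blocks $\xi\eta^ju^*$ add up to $\sigma\widehat S^{\,T}\otimes\sum_{N/2\le l<N}y^l$. The total is $\widehat S\otimes J_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $m$ be large, and take the direct sum of the matrices from Proposition~\ref{sign} over all layers. This is a weighing matrix, because all summands have the same weight. Each vertex lies in $\kappa$ layers. So each of the $2Nn$ points of $(\bigsqcup V_v)\times\Z_2\times\Z_N$ labels exactly $\kappa\mu$ rows and $\kappa\mu$ columns, which we number arbitrarily.

We now have $\kappa\mu\times\kappa\mu$ blocks of size $2Nn$. By Proposition~\ref{tiling} their supports add up to $\widehat{J_n}\otimes J_N=J_{2Nn}$. Since $\kappa\mu=2h\kappa K^2$ is a Hadamard order, Lemma~\ref{flat} produces a Hadamard matrix of order
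$$\kappa\mu\cdot2Nn=c_5m,\qquad c_5=8h^3K^5\kappa^2\nu.$$

This covers all $m\ge m_0$, say. For each $m<m_0$, Lemma~\ref{poly} provides a round number $K_m\in\cK_{c_2}(m)$. Map the interval onto $\Z_m$ and apply Lemma~\ref{flat}. This shows that $c_2K_m^2m$ is a Hadamard order.

Choose a round number $c$ divisible by $c_5$ and by all these numbers $c_2K_m^2$. If $m\ge m_0$, then $cm=c_5m'$ with $m'\ge m_0$. If $m<m_0$, then $cm$ is a round multiple of $c_2K_m^2m$. In both cases $cm$ is a Hadamard order. Finally, $c$ divides a power of $2q$.
\end{proof}

\section{Consequences for Concrete Alphabets}

A Butson matrix $BH(n,k)$ is a complex $n\times n$ matrix with orthogonal rows whose entries are $k$-th roots of unity.

\begin{corollary}
For each $k\ge2$ there is a constant $c$ such that a $BH(cm,k)$ exists for every $m\ge1$. In particular, there is an absolute constant $t$ such that a real Hadamard matrix of order $2^tm$ exists for every $m\ge1$.
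\end{corollary}

\begin{proof}
Take for $q$ a prime divisor of $k$, and apply a nontrivial character of $G$ to the matrices of Theorem~\ref{main}.
\end{proof}

\begin{example} {\it Codes.}
Let $n$ be divisible by $(2q)^t$, and write the matrix of Theorem~\ref{main} additively. Its rows and their translates by constant vectors form a $q$-ary code of length $n$ with $qn$ words and minimum distance $(1-1/q)n$. Thus the Plotkin bound at this distance is attained for all lengths in an arithmetic progression.
\end{example}

\begin{remark}
For odd $q$, no odd constant can replace $(2q)^t$. This is the determinant obstruction of \cite{dL}. Let $p$ be the prime dividing $q$, let $c$ be odd, and choose an odd prime $\ell\nmid c$ that is a primitive root modulo $p$. A matrix of order $n=c\ell$ would give an element $d$ of the $p$-th cyclotomic ring with $d\bar d=n^n$. The prime $\ell$ is inert, so it divides $d\bar d$ to an even power. But it divides $n^n$ to the odd power $n$.
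\end{remark}

\begin{prob}
We have not computed $t$, and our argument makes it very large. What is the smallest constant that can replace $(2q)^t$? For $q=2$, the Hadamard conjecture says that it is $4$.
\end{prob}

\end{document}
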